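# Planar branched polymers are fractal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kenyon and Winkler asked for the diameter and the scaling limit of a uniformly random branched polymer of $n$ discs in the plane. We prove that, for some $\varepsilon>0$, its diameter lies between $n^{1/2+\varepsilon}$ and $n^{1-\varepsilon}$ outside an event of superpolynomially small probability. Rescaled by its mean diameter, the polymer is tight, and every subsequential limit has box dimension between $1+\varepsilon$ and $2-\varepsilon$.

## 1. Introduction

A *polymer* is a finite set $Z\subset\mathbb R^2$ whose points are at mutual distance at least $1$ and whose unit-distance graph is connected. Its points are the centres of non-overlapping discs of diameter $1$. Parametrizing polymers by their edge angles defines the uniform law $P_n$ on polymers with $n$ points. Let $Z_n$ have this law, with one of its points at the origin, and let $d(Z)$ denote Euclidean diameter.

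### Previous results

Brydges and Imbrie [3] computed the volume of the space of polymers in two and three dimensions. Kenyon and Winkler [11] gave elementary proofs and showed that the three-dimensional polymer has Euclidean diameter of order $\sqrt n$. Their open problems 3 and 4 ask for the planar diameter and for the scaling limit.

To my knowledge, no bounds on the planar diameter were known beyond the trivial $c\sqrt n\le d(Z_n)<n$. The Parisi–Sourlas relation [15] expresses the size exponent $\nu$ through the counting exponent, but it degenerates in dimension two. Numerical work on lattice models gives $\nu\approx0.641$ [9, 10].

For lattice trees in high dimensions, the exponent and the scaling limit are known [5, 7]. Self-avoiding walk on $\mathbb Z^d$ is sub-ballistic [6], with a quantitative version in [1], and the preprint [14] announces the exponent $3/4$ on the honeycomb lattice. None of these results applies to planar branched polymers.

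### New results

**Theorem 1.** There is $\varepsilon>0$ such that, for every $p$,
$$P_n\big(n^{1/2+\varepsilon}\le d(Z)\le n^{1-\varepsilon}\big)\ge 1-C_p\,n^{-p}.$$

**Theorem 2.** Let $R_n=\mathbb E\,d(Z_n)$. There are $C,\varepsilon>0$ such that:

1. $P_n(tR_n\le d(Z)\le R_n/t)\ge1-Ct$ for all $n\ge2$ and $0<t<1$.
2. The sets $Z_n/R_n$ are tight in the Hausdorff metric. Every subsequential limit is almost surely a continuum whose lower and upper box dimensions lie in $[1+\varepsilon,\,2-\varepsilon]$.

The lower bound in Theorem 1 also holds for the combinatorial diameter, which is at least $d(Z)$. I do not prove an upper bound for that diameter, the existence of $\nu$, or uniqueness of the scaling limit.

### Method

Cutting an edge writes a polymer as two touching polymers. Their relative position lies on the boundary of the set of overlapping positions, and the edge is the normal vector there. Sums over edges are therefore fluxes, which the divergence theorem controls. The same sums telescope along paths of the tree. Comparing the two evaluations gives estimates that are uniform in the scale.

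This identity is an elementary relative of the Ward identities of [4] and of the boundary cancellation in [11]. Joining and locally modifying lattice polymers are classical techniques [12, 13]. The length argument of Section 5 is in the spirit of [2, 8].

**Notation.** We write $\#Z$ for cardinality, $|A|$ for area, $B(x,r)$ for an open disc, and $A^r=\{x:\operatorname{dist}(x,A)<r\}$. Constants $c,C>0$ may change from line to line and are absolute unless subscripted.

## 2. Cutting an edge

For each tree on $\{1,\dots,n\}$, give the edges unit length and independent uniform directions, and discard overlapping configurations. Sum these measures over all trees, forget the labels, and divide by $n!$. This defines a measure $\mu_n$ on polymers modulo translation, proportional to $P_n$. Put $\mu=\sum_n\mu_n$, and define a measure $m$ on positioned polymers by
$$\int\Phi\,dm=\iint\Phi(Z+u)\,du\,\mu(dZ).$$
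Both $\mu$ and $m$ are rotation invariant.

The squared distance between two nonadjacent vertices is a nonconstant trigonometric polynomial in the angles, and this polynomial determines the pair. So almost everywhere the unit-distance graph is a tree and the diameter is attained by a unique pair. Moreover $d(Z)$ has no atoms in $(1,\infty)$.

The *drawing* of a polymer is the union of its edges. If the drawings of $X$ and $Y$ meet, then $\operatorname{dist}(X,Y)\le1$.

Removing an oriented edge $e=(x,y)$ from $Z$ leaves components $X_e\ni x$ and $Y_e\ni y$. We also write $e$ for the vector $y-x$. Sums over $e$ include both orientations. Let
$$S=S(X,Y)=\{u:\operatorname{dist}(X,Y+u)<1\}=\bigcup_{x\in X,\,y\in Y}B(x-y,1),$$
and let $\mathbf n$ be its outer normal.

**Lemma 3.** For measurable $\Phi\ge0$,
$$\int\sum_e\Phi(X_e,Y_e,e)\,m(dZ)=\frac1{2\pi}\iint\int_{\partial S}\Phi(X,Y+u,\mathbf n(u))\,|du|\,m(dX)\,\mu(dY).$$
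If $\Phi$ is translation invariant, the same holds with $\mu$ in place of $m$.

*Proof.* A labelled polymer with an oriented edge consists of a partition of the labels into sets of sizes $k$ and $l$, polymers $X,Y$ on these sets, points $x\in X$ and $y\in Y$, and a uniform unit vector $e$. The relative position is $u=x-y+e$. There is no overlap exactly when $u\in\partial S$, and then $\mathbf n(u)=e$ almost everywhere. The centres $x-y$ are almost surely distinct, so $\partial S$ is covered once. Finally, $\binom{k+l}{k}/(k+l)!=1/(k!\,l!)$. ∎

For a vector-valued function $V(X,Y)$, this gives the **flux identity**
$$\int\sum_e e\cdot V(X_e,Y_e)\,m(dZ)=\frac1{2\pi}\iint\Big(\int_{\partial S}V(X,Y+u)\cdot\mathbf n\,|du|\Big)m(dX)\,\mu(dY).\tag{1}$$
Again $\mu$ replaces $m$ when $V$ is translation invariant.

In our applications the polymers have bounded size, and lie in a bounded region when $m$ is used, so the integrals converge absolutely. Often $V$ is a multiple of $\nabla H(u)$, where $H$ is locally Lipschitz and is $C^1$ near almost every point of $\partial S$. Bounds on $\Delta H$ are then meant in the sense of distributions. To deduce a flux bound, apply the divergence theorem to a mollification of $H$ and use bounded convergence.

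As a first example, let $\kappa(v)=v/\max(1,|v|^2)$, so that $\operatorname{div}\kappa=2\cdot\mathbf 1_{|v|<1}$. Take
$$V(X,Y)=\mathbf 1_{\#X+\#Y=n}\sum_{x\in X,\,y\in Y}\kappa(y-x).\tag{2}$$
The edges with $x\in X_e$ and $y\in Y_e$ sum to $y-x$. Hence $\sum_e e\cdot V=n(n-1)$ when $\#Z=n$. The flux is $2\pi\,\#X\,\#Y$. If $a_n/n$ is the mass of $\mu_n$, then (1) reads $(n-1)a_n=\sum_{k=1}^{n-1}a_ka_{n-k}$, so $a_n=1$. This is the planar Brydges–Imbrie formula:
$$P_n=n\mu_n.\tag{3}$$

We need two geometric lemmas. Call $e$ *$\ell$-central* if $d(X_e)>\ell$ and $d(Y_e)>\ell$.

**Lemma 4.** If the vectors $(v_b)_{b\in Z}$ sum to zero, then
$$\sum_{e\ \ell\text{-central}}e\cdot\sum_{b\in Y_e}v_b\ \ge\ 2\sum_b v_b\cdot b-2(\ell+1)\sum_b|v_b|.$$

*Proof.* If there are central edges, they form a subtree $T$, and every component of $Z\setminus T$ has diameter at most $\ell$. If there are none, orient each edge away from a side of diameter at most $\ell$, and let $T$ be a sink. The same property then holds.

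Let $b'$ be the first vertex of $T$ on the path from $b$, so $|b-b'|\le\ell+1$. Fix $o\in T$. The central edges oriented away from $o$ contribute $\sum_b v_b\cdot(b'-o)=\sum_bv_b\cdot b'$. Their reversals contribute the same amount. ∎

**Lemma 5.** Let $x\in X$ and $y\in Y$, with $X\not\subset B(x,h)$ and $Y\not\subset B(y,h)$. Let $Y_\theta$ be $Y$ rotated about $y$ by the angle $\theta$. For every interval $I$ of length $1$,
$$\int_I\big|\{u\in S(X,Y_\theta):|y+u-x|\le2h\}\big|\,d\theta\ge ch^2.$$

*Proof.* Take paths $\alpha,\beta:[0,1]\to\mathbb R^2$ in the drawings of $X$ and $Y_\theta$, starting at $x$ and $y$ and stopped at distance $h$. Let $a,b$ be their displacements. If $a,b$ are independent, then $(s,t)\mapsto\alpha(s)-\beta(t)$ induces a map $\mathbb R^2/\mathbb Z^2\to\mathbb R^2/(\mathbb Za+\mathbb Zb)$. This map is homotopic to an isomorphism, hence onto. So the points $\alpha(s)-\beta(t)$ cover area at least $|\det(a,b)|=h^2|\sin(\theta-\theta_0)|$. They all lie in $\overline S$, within $2h$ of $x-y$. ∎

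## 3. Every scale has weight of order one

Put $D(I)=\mu(d\in I)$ and $D_n(I)=\mu(d\in I,\ \#Z\le n)$. By (3), $D$ has infinite total mass. Since $\#Z\le C(1+d)^2$, we also have $D[0,t]\le C\log t$ for $t\ge2$.

**Proposition 6.**

(a) $\frac1{64}<D[\ell,16\ell]\le C$ for all $\ell\ge2$.

(b) For all large $n$ there is $\xi_n\ge16$ such that $D_n[\xi_n/8,2\xi_n]=\frac1{64}$ and $D_n[t,\infty)\le C(\xi_n/t)^2$ for $t\ge\xi_n$.

*Proof.* Let $H(u)=d(X\cup(Y+u))$. This function is convex and $1$-Lipschitz.

*A quadratic inequality.* Fix $t\ge16$ and $n\le\infty$. Put
$$\tilde H=\max(H,t)-\max(H,2t),\qquad V=\mathbf 1\{d(X),d(Y)>t/8,\ \#X+\#Y\le n\}\,\nabla\tilde H.$$
The sum $\sum_ee\cdot V$ vanishes unless $\#Z\le n$ and $t\le d(Z)\le2t$. In that case, apply Lemma 4 to the two outward unit vectors at the ends of the diameter. It shows that the sum is at least $2t-4(t/8+1)\ge t$.

The measure $\Delta\tilde H$ is at most $\Delta\max(H,t)$. It is supported on $\{H\le2t\}$, which lies in a closed disc of radius $2t$. The Laplacian of a convex $1$-Lipschitz function gives that disc mass at most $4\pi t$. So the flux is at most $4\pi t$, and it vanishes unless $d(X),d(Y)\le2t$. By (1),
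$$D_n[t,2t]\le2f(t)^2,\qquad\text{where } f(t)=D_n[t/8,2t].\tag{4}$$

*Iteration.* The function $f$ is continuous on $[16,\infty)$. Suppose $f(t_0)\le1/64$. At a first $t_1>t_0$ with $f(t_1)=1/32$, splitting $[t_1/8,2t_1]$ into four dyadic intervals and using (4) would give
$$f(t_1)\le f(t_0)+8/32^2<1/32.$$
Hence $f<1/32$ on $[t_0,\infty)$. The numbers $M_j=\sup_{t\ge8^jt_0}f(t)$ satisfy $M_{j+1}\le8M_j^2$, so $8M_j\le4^{-2^j}$. In particular $D_n[t,\infty)\le C(t_0/t)^2$ for $t\ge t_0$.

For $n=\infty$ this contradicts the infinite mass of $D$, which proves the lower bound in (a). For large finite $n$ we therefore have $f(16)>1/64$, while $f$ eventually vanishes. Choosing $\xi_n$ with $f(\xi_n)=1/64$ proves (b).

*The upper bound.* Let $\ell\ge1$ and $V=\mathbf 1\{d(X),d(Y)\in[\ell,2\ell]\}\,\nabla(H^2/2)$. The contributing edges form a subpath of the path joining the ends of the diameter of $Z$. Thus $\sum_ee\cdot V\le2d(Z)^2$, and the sum vanishes unless $d(Z)\in[\ell,8\ell]$.

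The convex function $H^2/2$ has Laplacian at least $2$ on the set $\{H>\max(d(X),d(Y))\}$. Let $(x',x)$ and $(y,y')$ realize the two diameters. That set contains $u$ whenever $|y+u-x|\le\ell/5$ and the angle between $x-x'$ and $y'-y$ is at most $1/2$. By Lemma 5, the flux averaged over rotations of $Y$ is at least $c\ell^2$. Hence
$$D[\ell,2\ell]^2\le C_0D[\ell,8\ell].$$

The numbers $x_j=D[2^j,2^{j+1}]/(3C_0)$ therefore satisfy $x_j^2\le\max(x_j,x_{j+1},x_{j+2})$. If $x_j>1$, then for every $k$ some $i\le j+2k$ has $x_i\ge x_j^{2^k}$. This contradicts $x_i\le C(i+1)$. So $x_j\le1$ for all $j$. ∎

## 4. A Harnack inequality

Call an event $G$ *external* to a set $\Omega$ if it is determined by $Z\setminus\Omega$ and implies $Z\not\subset\Omega$. It is then external to every subset of $\Omega$.

The next lemma says that a polymer which narrowly misses a large disc can grow a branch into it at bounded cost.

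**Lemma 7.** Let $\ell\ge2$, $\rho=100\ell$ and $i\in\{0,1\}$. Let $G$ be external to $B(x,2\rho)$, and let $G^*=G\cap\{\rho\le\operatorname{dist}(x,\cdot)<1.001\rho\}$. Then
$$\int_{G^*}\int_{\ell\le d(Y)\le16\ell}\Big(\frac{\#Y}{\#X+\#Y}\Big)^i\mu(dY)\,m(dX)\le C\int_{G,\ Z\text{ meets }B(x,\rho)}\Big(\frac{\#(Z\cap B(x,2\rho))}{\#Z}\Big)^im(dZ).$$

*Proof.* Take $x=0$ and $U=B(0,\rho)$. By monotone convergence we may assume that $G$ confines the polymer to a bounded set. Let $f(y)=\frac12(\rho-|y|)_+^2$, let $b(Y)$ be the point of $Y$ nearest to $0$, and put
$$V=w\,\nabla f(b(Y)),\qquad w=\mathbf 1\{X\in G,\ X\cap U=\emptyset,\ \ell\le d(Y)\le16\ell\}\Big(\frac{\#Y}{\#X+\#Y}\Big)^i.$$

*The sum over edges.* If $e$ contributes, then $Y_e$ meets $U$, so $Y_e\subset B(0,2\rho)$. Hence $Z\in G$ and $b(Y_e)=b(Z)$. Also $|\nabla f(b(Z))|\le17\ell$, because $b(Z)$ is within $17\ell$ of $X_e$.

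Fix $o\in Z\setminus B(0,2\rho)$. Every contributing edge lies on the oriented path from $o$ to $b(Z)$. Along this path $X_e$ increases and $Y_e$ decreases. So the contributing edges form a subpath, of diameter at most $17\ell$, on which $w$ is monotone. Summation by parts gives $|\sum_ee\cdot V|\le(17\ell)^2\max_ew$. Thus the left side of (1) is at most $C\ell^2$ times the right-hand integral in the lemma.

*The flux.* We have $V(X,Y+u)=w\nabla H(u)$, where $H(u)=\max_{y\in Y}f(y+u)$ and $w$ does not depend on $u$. Suppose $w>0$. For $u$ near $\overline S$, the set $Y+u$ lies in $\{|y|>2\rho/3\}$. In that region $f$ is $C^1$ and $\Delta f\ge\frac12\mathbf 1_U$. Maxima of subharmonic functions are subharmonic. Hence, near $\overline S$, $H$ is subharmonic, and $H-|u|^2/8$ is subharmonic where $H>0$. The flux is therefore at least
$$\tfrac w2\,\big|\{u\in S:Y+u\text{ meets }U\}\big|.$$

Let $X\in G^*$, let $a=b(X)$, and let $(y,y')$ realize $d(Y)$. Suppose that the angle between $y'-y$ and $-a$ is at most $1/2$ and that $|y+u-a|\le\ell/5$. Then
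$$|y'+u|\le|a|-\ell/2+\ell/5<\rho.$$
By Lemma 5, the flux averaged over rotations of $Y$ is at least $cw\ell^2$. Now apply (1). ∎

**Corollary 8 (Harnack inequality).** Let $\rho\ge200$ and let $G$ be external to $\Omega$. Suppose $x$ and $y$ are joined by a curve of length $L$ whose $2\rho$-neighbourhood lies in $\Omega$. Then
$$m(G,\ Z\text{ meets }B(y,\rho))\le C^{1+L/\rho}\,m(G,\ Z\text{ meets }B(x,\rho)).$$

*Proof.* For $z$ on the curve, Lemma 7 with $i=0$ and Proposition 6(a) give
$$m(G,\ Z\text{ meets }B(z,1.001\rho))\le C\,m(G,\ Z\text{ meets }B(z,\rho)).$$
Move along the curve in steps of length at most $\rho/1000$. ∎

## 5. Polymers are thicker than curves

**Proposition 9.** There is $\varepsilon>0$ such that, for $r\ge200$ and $s/r$ sufficiently large,
$$\mu\big(d\ge s,\ |Z^r|\le rs\,(s/r)^\varepsilon\big)\le Ce^{-c\sqrt{s/r}}.$$

*Proof.* Consider a grid of half-open squares of side $h\ge200^2$, and let $N_h$ be the number of squares met by $Z$. Divide each square $Q$ into $20\times20$ subsquares, and put discs $U_1,\dots,U_{400}$ of radius $h/200$ at their centres. Call $Q$ *full* if $Z$ meets all these discs. Write $2Q$ and $3Q$ for the concentric open squares of sides $2h$ and $3h$.

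*Step 1: one square.* We claim that if $G$ is external to $3Q$, then
$$m(G,\ Z\text{ meets }Q)\le C\,m(G,\ Q\text{ is full}).\tag{5}$$
Let $G_j$ be the event that $G$ holds and $Z$ meets each of $U_1,\dots,U_j$. It is external to $3Q\setminus(U_1\cup\dots\cup U_j)$. A polymer in $G$ that meets $Q$ also meets one of $O(1)$ discs of radius $h/200$ centred on $\partial(2Q)$. Join each of these to $U_{j+1}$ by a curve that, inside $Q$, follows sides of subsquares until it reaches the subsquare of $U_{j+1}$. Corollary 8 gives $m(G_j,\ Z\text{ meets }Q)\le C\,m(G_{j+1})$. Iterating proves (5).

*Step 2: many squares.* Let $s\ge36h$. Split the grid into nine classes, within each of which the squares $3Q$ are disjoint. Fix a class, and a box $\Lambda\supset B(0,3s)$ of side $O(s)$ tiled by its squares $3Q$.

Condition $m$ on $Z\subset\Lambda$ and on the set $I$ of squares of this class met by $Z$, where $\#I\ge2$. By (5), each square of $I$ is full with probability at least $c$, given the status of the others. By comparison with a binomial variable, at least $c\,\#I$ of them are full, except with probability $e^{-c\#I}$. The conditioning events have total measure at most $|\Lambda|\,D[h,Cs]\le Cs^2\log(s/h)$.

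If $d(Z)\ge s$, then some class has $\#I\ge N_h/9\ge s/(18h)$. So, outside a set of $m$-measure $Cs^2e^{-cs/h}$, every $Z\subset B(0,3s)$ with $d(Z)\ge s$ has at least $cN_h$ full squares.

*Step 3: length.* Let $L_h$ be the infimum of the lengths of connected finite unions of segments that pass within distance $h$ of every point of $Z$. Then
$$d(Z)-2h\le L_h\le4hN_h\le C|Z^h|/h.$$

Let $\Gamma$ be admissible for $L_{h/200}$. In the interior of a full square it has length at least $400(h/40-h/100)=6h$. In every full square, replace this part by the boundary of the square. The result is connected and admissible for $L_h$, and each replacement saves at least $2h$. So $cN_h$ full squares force
$$L_{h/200}\ge(1+c)L_h.\tag{6}$$

Property (6) is translation invariant. A polymer with $d\le2s$ lies in $B(0,3s)$ for a set of translations of area at least $\pi s^2$. Thus (6) fails on a subset of $\{s\le d\le2s\}$ of $\mu$-measure at most $Ce^{-cs/h}$. Summing over dyadic multiples of $s$ gives the same bound on $\{d\ge s\}$.

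Apply (6) for all $h=200^jr\le\sqrt{rs}$ with $j\ge1$. Outside a set of measure $Ce^{-c\sqrt{s/r}}$ we obtain $L_r\ge cs(s/r)^{c}$. Since $|Z^r|\ge crL_r$, the proposition follows. ∎

## 6. Disjoint polymers have few close contacts

Fix a positioned polymer $X$ and a number $r\ge r_0:=20\cdot2^{11}$. In this section $m$ acts on a second polymer $Y$, which may overlap $X$. A *hit* is a point of $Y$ at distance less than $1+1/r$ from $X$.

**Lemma 10.** Let $x\in X$ and $t\ge r$, with $X\not\subset B(x,3t)$. If $G$ is external to $B(x,10t)$, then
$$m(G,\ Y\text{ meets }B(x,t))\le C\,m(G,\ Y\text{ has a hit in }B(x,10t)).$$

*Proof.* Let $E$ be the event on the right. Since $X$ is connected, $A=X\cap B(x,t)$ has at least $t\ge r$ points. For $a\in A$ put $\ell_a=\operatorname{dist}(a,Y)$. On the left-hand event, $\ell_a<2t$ for every $a\in A$.

*Large gaps.* Let $h$ be a power of $2$ with $r_0\le20h\le2t$. The drawing of $X$ contains a path from distance $10h$ to distance $20h$ from $a$. Stop it when its $\ell^\infty$-diameter reaches $h$. The stopped path $\alpha$ lies in a square $Q$ of side $h$ and joins two opposite sides, say the left and right ones.

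Let $Q'$ be the congruent square directly above $Q$, with centre $q$. Let $\Gamma$ be the union of the left, top and right sides of the rectangle $Q\cup Q'$. This rectangle lies in $\{y:7h<|y-a|<13h\}$. Put
$$N=B(a,h)\cup\Gamma^1,\qquad G_h=G\cap\{Y\cap N=\emptyset\}.$$
The event $G_h$ is external to $B(a,50h)\setminus N$.

If $G$ holds and $20h\le\ell_a<40h$, then $G_h$ holds, and $Y$ meets one of $O(1)$ discs of radius $h/10$ centred in the annulus $20h\le|y-a|\le40h$. Join each centre to $q$ by going around the rectangle and then up through its open bottom side. Corollary 8 gives
$$m(G,\ 20h\le\ell_a<40h)\le C\,m(G_h,\ Y\text{ meets }B(q,h/10)).$$

On the last event, the drawing of $Y$ leaves the rectangle without meeting $\Gamma$. It therefore crosses $Q$ from top to bottom and meets $\alpha$, so $E$ holds. On this event we also have $h\le\ell_a<13h$, which a given $Y$ satisfies for at most four values of $h$. Summing over $h$,
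$$m(G,\ r_0\le\ell_a<2t)\le C\,m(E).\tag{7}$$

*Bounded gaps.* Suppose $1<\ell_a<r_0$. We claim that the set
$$T_a=\{y:\operatorname{dist}(y,Y)=1,\ |y-a|<\ell_a-\tfrac12\}$$
has length at least $2\min(\ell_a-1,\frac14)$. Choose coordinates with $a=0$ and $(\ell_a,0)\in Y$. For $|v|<\min(\ell_a-1,\frac14)$, the segment from $(0,v)$ to $(\ell_a-\frac34,v)$ starts outside $Y^1$ and ends inside it. Each such segment meets $T_a$, which proves the claim.

For $y\in T_a$, the set $Y\cup\{y\}$ is a polymer, and it belongs to $G$ if $Y$ does. The added point can be recovered as the point nearest to $a$. Lemma 3, with a single point as the second piece, gives
$$m(G,\ \tfrac32\le\ell_a<b)\le4\pi\,m(G,\ \ell_a<b-\tfrac12)\qquad(b\le r_0).$$
Iterating this a bounded number of times and using (7), we get
$$m(G,\ \ell_a<2t)\le C\,m(E)+C\,m(G\setminus E,\ \ell_a<\tfrac32).\tag{8}$$

*Narrow gaps.* On the last event $\ell_a\ge1+1/r$, so $T_a$ has length at least $2/r$. Adding $y\in T_a$ produces a polymer in $E$ whose only hit in $B(x,10t)$ is $y$. This polymer determines $y$, and at most nine points $a\in X$ lie within distance $1$ of $y$. By Lemma 3,
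$$\frac1{\pi r}\sum_{a\in A}m(G\setminus E,\ \ell_a<\tfrac32)\le9\,m(E).$$
Averaging (8) over $a\in A$ completes the proof. ∎

We measure the number of contacts at resolution $r$ by
$$K(X,Y)=r^{-2}\,|X^{4r}\cap Y^{4r}|.$$

**Proposition 11.** There is $\delta\in(0,\frac12]$ such that, if $10^6r\le\sigma\le\tau$ and $d(X)\ge\sigma$, then
$$\int_{\text{no hit},\ \sigma\le d(Y)\le\tau}K(X,Y)\,m(dY)\le C\Big(\frac r\sigma\Big)^\delta\Big(\frac\tau\sigma\Big)^2|X^\sigma|.$$

*Proof.* Fix $z\in X$ and let $G=\{Y\subset B(z,2\tau),\ Y\not\subset B(z,\sigma/3)\}$. Define
$$q(t)=m\big(G,\ Y\text{ has a hit in }B(z,\sigma/50),\text{ and its set of hits has diameter}\le t\big).$$
The polymers counted have diameter in $[\sigma/4,4\tau]$, and each shape has translations of area at most $Cd(Y)^2$ available. By Proposition 6(a), $q(t)\le C\tau^2$ for all $t$.

We claim that
$$q(t)\le C\big(q(100t)-q(t)\big)\qquad(r\le t\le\sigma/1000).\tag{9}$$
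Cut $B(z,\sigma/50)$ into cells $P$ by a grid of side $t$, and choose $z_P\in P$. Let $\Omega_P=\{y:10t<|y-z_P|<50t\}$. Let $G_P$ be the event that $G$ holds, there is a hit in $P$, and all hits outside $\Omega_P$ lie in $B(z_P,3t)$. Then $G_P$ is external to $\Omega_P$, and $q(t)\le\sum_Pm(G_P)$.

If $G_P$ is nonempty, then $X$ has a point $x$ within distance $1$ of the circle $|y-z_P|=30t$. Every $Y\in G_P$ also comes within distance $1$ of this circle. Corollary 8 along the circle, followed by Lemma 10, gives
$$m(G_P)\le C\,m(G_P,\ Y\text{ meets }B(x,t))\le C\,m(G_P,\ Y\text{ has a hit in }B(x,10t)).$$
On the last event the set of hits has diameter in $(t,100t]$ and meets $P$. So each $Y$ occurs for only $O(1)$ cells, and (9) follows. Iterating (9) gives
$$q(180r)\le C(r/\sigma)^\delta\tau^2.$$

Let $\mathcal N$ be a maximal $r$-separated subset of $X$. Then
$$K(X,Y)\le25\pi\,\#\{x\in\mathcal N:Y\text{ meets }B(x,9r)\}.$$
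Let $x\in\mathcal N\cap B(z,\sigma/100)$. Every $Y$ in the domain of integration that meets $B(x,9r)$ lies in $G$. Apply Lemma 10 with $t=9r$ to the event $G\cap\{\text{no hit outside }B(x,90r)\}$. It bounds the measure of these $Y$ by
$$C\,m\big(G,\ \text{the set of hits is nonempty and lies in }B(x,90r)\big).$$
These events have bounded overlap as $x$ varies, so their measures sum to at most $Cq(180r)$. Finally, $X$ is covered by $C|X^\sigma|/\sigma^2$ discs $B(z,\sigma/100)$ with $z\in X$. ∎

## 7. Polymers do not fill space

If a polymer filled a region, the area of its $r$-neighbourhood would barely depend on $r$. We show that this would require many contacts between the two sides of its central edges, contradicting Proposition 11.

Fix a smooth nonincreasing function $\varphi$ with $\varphi=1$ on $[0,1]$ and $\varphi=0$ on $[2,\infty)$. For a finite set $Z$ put
$$f_Z(x)=\varphi(\operatorname{dist}(x,Z)/r)=\max_{b\in Z}\varphi(|x-b|/r),\qquad F_r(Z)=\int f_Z.$$
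Then $|Z^r|\le F_r(Z)\le|Z^{2r}|$, and $F_r$ is subadditive under unions. It is a $C^1$ function of the points when they are distinct. Its gradient $v_b$ in the point $b$ is the integral of $\nabla_b\,\varphi(|x-b|/r)$ over the Voronoi cell of $b$.

**Lemma 12.** Let $r\ge1$ and $M\ge6$.

(a) For almost every polymer $Z$,
$$\sum_{e\ Mr\text{-central}}e\cdot\sum_{b\in Y_e}v_b\ge3F_r-C_M(F_{2r}-F_r).$$

(b) The function $H(u)=F_r(X\cup(Y+u))$ satisfies $|\nabla H|\le CrK$ and $\Delta H\ge-CK$, where $K=K(X,Y+u)$.

*Proof.* (a) Let $J=\int|\varphi'(\operatorname{dist}(x,Z)/r)|\,dx$. We have $\sum_bv_b=0$ and $r\sum_b|v_b|\le J$. Differentiating $F_{\lambda r}(\lambda Z)=\lambda^2F_r(Z)$ at $\lambda=1$ gives
$$\sum_bv_b\cdot b=2F_r-r\,\partial_rF_r\ge2F_r-2J.$$
By Lemma 4, the sum in (a) is at least $4F_r-3MJ$.

Since $\varphi'=0$ wherever $\varphi=1$, compactness gives $3M|\varphi'|\le\varphi+C_M(1-\varphi)$ on $[0,2]$. On that interval $1-\varphi(t)=\varphi(t/2)-\varphi(t)$. Hence $3MJ\le F_r+C_M(F_{2r}-F_r)$.

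(b) Fix $u_0$, and let $E$ be the intersection of the closures of $X^{2r}$ and $(Y+u_0)^{2r}$. Choose a smooth function $0\le\eta\le1$ that equals $1$ on $E^{r/2}$, is supported in $E^r$, and satisfies $|\Delta\eta|\le C/r^2$. For $u$ near $u_0$, the function $\min(f_X,f_{Y+u})$ vanishes outside $E^{r/2}$. Hence
$$H(u)=\text{const}+\int\eta\,\max(f_X,f_{Y+u})-\int\eta\,f_{Y+u}.$$
Both integrals are $C|E^r|/r$-Lipschitz in $u$.

At each point, $\max(f_X,f_{Y+u})$ is a maximum of smooth functions of $u$ with Hessians bounded by $C/r^2$. So the first integral has Laplacian at least $-C|E^r|/r^2$. The second has Laplacian $\int f_{Y+u}\,\Delta\eta$, of absolute value at most $C|E^r|/r^2$. Finally, $|E^r|\le r^2K(X,Y+u)$ for $u$ near $u_0$. ∎

**Proposition 13.** There is $\varepsilon>0$ such that, for $r\ge s^{3/4}$ and $s/r$ sufficiently large, and for every $p$,
$$\mu\big(d\le s,\ |Z^r|\ge s^2(r/s)^{\varepsilon}\big)\le C_p\,(r/s)^p.$$

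*Proof.* We will choose a power of two $M\ge10^6$ and then $\beta\in(0,\delta/10]$, both independent of $p\ge2$. Until the last paragraph, $r$ and $s$ are powers of two with $s^{3/4}\le r\le s$. Put
$$\psi(d)=(1-d/s)_+^p,\qquad a(r)=\Big(\int_{d\ge r}\psi(d(Z))\,F_r(Z)^p\,d\mu\Big)^{1/p}.$$
Since $F_r\le Cd^2$ when $d\ge r$, Proposition 6(a) gives $a(r)\le Cs^2$. We claim that
$$a(r)\le C_p\,s^2(r/s)^\beta.\tag{10}$$

*Choice of scale.* Given $s$, choose $r$ to maximize $a(r)r^{-\beta}$. It suffices to prove (10) for this $r$. Write $a=a(r)$ and $F=F_r$. By maximality,
$$a(\sigma)\le(\sigma/r)^\beta a\qquad\text{for powers of two }\sigma\in[r,s].\tag{11}$$
We may assume $a\ge s^2(r/s)^\beta$. We show that this is impossible when $r/s$ is small enough in terms of $p$, which proves (10).

Below, $o(1)$ refers to $r/s\to0$ with $p,M,\beta$ fixed. Note that $r\ge(s/r)^3$, so $r\ge r_0$ in this limit. Put
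$$\theta=s^2(r/s)^{2\beta},\qquad\sigma_*=s(r/s)^{2\beta}.$$
Choose a smooth nondecreasing function $g$ with $g(x)=0$ for $x\le\theta$, with $g(x)=x^{p-1}$ for $x\ge2\theta$, and with $g(x)\le x^{p-1}$ for all $x\ge0$. With $H$ as in Lemma 12, apply (1) to
$$V=\mathbf 1\{d(X),d(Y)>Mr\}\ \psi(d(X\cup Y))\,g(H)\,\nabla H.$$

*The sum over edges.* If $g(F)>0$, then $d\ge2r$. Since $(2\theta)^pD[r,s]\le C_p\theta^p\log(s/r)=o(a^p)$, we have
$$\int\psi\,g(F)\,F\,d\mu=(1-o(1))\,a^p.$$
Hölder's inequality and (11) give
$$\int\psi\,g(F)\,F_{2r}\,d\mu\le a^{p-1}a(2r)\le2^\beta a^p.$$
By Lemma 12(a), the left side of (1) is at least
$$\big(3-C_M(2^\beta-1)-o(1)\big)\,a^p.\tag{12}$$

*The flux.* The field has compact support in $u$, so its flux equals $-\int_{S^c}\operatorname{div}V$. We may drop the nonpositive term $-\psi\,g'(H)|\nabla H|^2$. Also $r|\psi'|\le\psi+(pr/s)^p$. By Lemma 12(b), the right side of (1) is at most
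$$C\iint\big(\psi(d(X\cup Y))+(pr/s)^p\big)\,g(F(X\cup Y))\,K(X,Y)\,m(dY)\,\mu(dX),\tag{13}$$
where the integral is over pairs with $\operatorname{dist}(X,Y)\ge1$ and $Mr<d(X),d(Y)\le s$.

This expression is symmetric in $X$ and $Y$. At the cost of a factor $2$, assume $F(X)\ge F(Y)$. Then bound $\psi(d(X\cup Y))$ by $\psi(d(X))$. Where the integrand is nonzero we have $F(X)\ge\theta/2$, and hence $d(X)\ge c\sqrt\theta\ge\sigma_*$.

Fix such an $X$. We always have $g(F(X\cup Y))\le2^pF(X)^{p-1}$. We split the integral of $g(F(X\cup Y))K$ over $Y$ into three parts.

1. **No hit and $d(Y)\le\sigma_*$.** Here $F(Y)\le C\sigma_*^2\le F(X)/p$, so $g(F(X\cup Y))\le3F(X)^{p-1}$. Proposition 11 with $\tau=2\sigma$ bounds this part by
$$CF(X)^{p-1}\sum_\sigma(r/\sigma)^\delta F_\sigma(X),$$
where $\sigma$ runs over the powers of two in $[Mr,\sigma_*]$. The constant does not depend on $p$.

2. **No hit and $d(Y)>\sigma_*$.** Proposition 11 with $\sigma=\sigma_*$ and $\tau=s$ bounds this part by
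$$C_pF(X)^{p-1}s^2(r/s)^{\delta(1-2\beta)-4\beta}.$$
The exponent is at least $5\beta$, so this is $o(1)F(X)^p$.

3. **$1\le\operatorname{dist}(X,Y)<1+1/r$.** For a finite set $A$ and $\lambda\ge1$ we have $|A^\lambda|\le\lambda^2|A^1|$, because Voronoi cells are star-shaped. Taking $A=X-Y$ shows that, for each shape $Y$, the relevant translations have area at most $Cs^2/r$. Also $K\le Cs^2/r^2$, and $s^2/r^3\le r/s$. So this part is at most
$$C_pF(X)^{p-1}s^2(r/s)\log(s/r)=o(1)F(X)^p.$$

Together the three parts are at most $C_ps^{2p}$. So the term $(pr/s)^p$ in (13) contributes at most $C_ps^{2p}(r/s)^p\log(s/r)=o(a^p)$. Hölder's inequality and (11) now bound (13) by
$$C\sum_\sigma(r/\sigma)^\delta a^{p-1}a(\sigma)+o(a^p)\le\big(C_1M^{-\delta/2}+o(1)\big)\,a^p,\tag{14}$$
where $C_1$ is absolute.

Choose $M$ with $C_1M^{-\delta/2}\le1$, and then $\beta$ with $C_M(2^\beta-1)\le1$. Now (12) and (14) give $2\le1+o(1)$. This contradiction proves (10).

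*Conclusion.* For general $r$ and $s$, apply (10) to the powers of two $r'\in[4r,8r)$ and $s'\in[2s,4s)$. The corresponding $\psi$ is at least $2^{-p}$ on $\{d\le s\}$. For large $s/r$, the condition $|Z^r|\ge s^2(r/s)^{\beta/2}$ forces $d\ge r'$. With $\varepsilon=\beta/2$, Markov's inequality bounds the measure in the proposition by $C_p(r/s)^{\beta p/2}$. Since $p$ is arbitrary, the proof is complete. ∎

## 8. Proofs of the theorems

Let $\varepsilon_0\in(0,1]$ be admissible in both Propositions 9 and 13.

### Proof of Theorem 1

By (3), $P_n\le n\mu$. A polymer with $n$ points satisfies $\pi n/4\le|Z^r|\le\pi r^2n$ for $r\ge1$.

Take $s=n^{1-\varepsilon_0/3}$ and $r=200$. For large $n$ we have $\pi r^2n\le rs(s/r)^{\varepsilon_0}$. Proposition 9 then gives $P_n(d\ge s)\le Cne^{-c\sqrt s}$.

Next take $s=n^{1/2+\varepsilon_0/20}$ and $r=s^{3/4}$. For large $n$ we have $\pi n/4\ge s^{2-\varepsilon_0/4}$. Proposition 13 then gives $P_n(d\le s)\le C_p\,ns^{-p/4}$ for every $p$. ∎

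### Passing to fixed size without loss

For Theorem 2 we cannot afford the factor $n$. Put $\bar P_n=\frac1n\sum_{k\le n}P_k$. By (3),
$$d\bar P_n=\frac{\#Z}{n}\,\mathbf 1_{\#Z\le n}\,d\mu\le d\mu.$$

**Lemma 14.** Let $n\ge2$ and $0<r\le s$. Let $\mathcal A\subset\{d\le s\}$ and $\mathcal B$ be translation-invariant events. Suppose that $X\in\mathcal B$ or $Y\in\mathcal B$ whenever $\operatorname{dist}(X,Y)<1$ and $X\cup Y$ is within Hausdorff distance $r$ of a member of $\mathcal A$. Then
$$P_n(\mathcal A)\le C\,(s/r)\,\bar P_n(\mathcal B).$$

*Proof.* Let $g=(1-\operatorname{dist}_{\rm Haus}(\cdot,\mathcal A)/r)_+$, and multiply the field (2) by $g(X\cup Y)$. The left side of (1) becomes $(n-1)\int g\,dP_n$.

As a function of $u$, $g(X\cup(Y+u))$ is $1/r$-Lipschitz. On its support, $|y+u-x|\le3s$ for all $x\in X$ and $y\in Y$. Since $|\kappa(v)|\le1/|v|$,
$$\int_S|\operatorname{div}V|\le\#X\,\#Y\,(2\pi+6\pi s/r).$$
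This integral vanishes unless $X\in\mathcal B$ or $Y\in\mathcal B$. By (3), the right side of (1) is at most $(1+3s/r)\sum_{k<n}2P_k(\mathcal B)$. ∎

### Proof of Theorem 2(1)

Let $n$ be large and write $\xi=\xi_n$. For $2\le\ell\le\xi/20000$, apply Lemma 7 with $i=1$ and
$$G=\{d(Z\setminus B(x,2\rho))\in[\xi/16,2\xi]\}.$$
Removing the points in $B(x,2\rho)$ from a polymer not contained in that disc changes its diameter by at most $10\rho$. So the right side of Lemma 7 is at most $C\rho^2D[\xi/16,3\xi]\le C\rho^2$.

On the left side, keep only the pairs with $\#X,\#Y\le n$ and $d(X)\in[\xi/8,2\xi]$. These shapes $X$ have $\mu$-measure $1/64$. Each belongs to $G^*$ for a set of translations of area
$$|X^{1.001\rho}\setminus X^\rho|\ge c\rho\xi,$$
as one sees by integrating over the lines perpendicular to its diameter. The left side is therefore at least $c\rho\xi\,\bar P_n(\ell\le d\le16\ell)$.

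Hence $\bar P_n(\ell\le d\le16\ell)\le C\ell/\xi$, and this is trivial for larger $\ell$. Also $\bar P_n(d\le2)\le C/n\le C/\xi$. Summing over scales gives $\bar P_n(d\le t)\le Ct/\xi$ for $t\ge1$.

Apply Lemma 14 with $(r,s)=(t,t)$ and with $(r,s)=(t/4,2t)$. Together with Proposition 6(b), it gives
$$P_n(d\le t)\le C\bar P_n(d\le3t)\le Ct/\xi\qquad(t\ge1),$$
$$P_n(t\le d\le2t)\le C\bar P_n(d\ge t/8)\le C(\xi/t)^2\qquad(t\ge8\xi).$$
Thus $c\xi\le R_n\le C\xi$, and part (1) follows. Small values of $n$ are absorbed in the constant. ∎

### Proof of Theorem 2(2)

Tightness follows from part (1), since $0\in Z_n$. Let $\mathcal Z$ be a subsequential limit. It is connected because $R_n\to\infty$, and its diameter is almost surely positive by part (1).

Fix $A>1$, and let $\lambda$ be large in terms of $A$. Put $s=AR_n$, $r=s/\lambda$ and $\varepsilon=\varepsilon_0/2$. Consider the events
$$\mathcal A_1=\{s/A^2\le d\le s,\ |Z^{2r}|\le s^2\lambda^{-1+\varepsilon}\},\qquad\mathcal A_2=\{d\le s,\ |Z^r|\ge s^2\lambda^{-\varepsilon}\}.$$
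For large $n$, Lemma 14 applies to them with
$$\mathcal B_1=\{d\ge s/(3A^2),\ |Z^{r}|\le s^2\lambda^{-1+\varepsilon}\},\qquad\mathcal B_2=\{d\le3s,\ |Z^{2r}|\ge\tfrac12s^2\lambda^{-\varepsilon}\}.$$
Propositions 9 and 13 give $\mu(\mathcal B_i)\le C_A\lambda^{-2}$. Hence $P_n(\mathcal A_1\cup\mathcal A_2)\le C_A/\lambda$ for large $n$.

Realize the convergence almost surely. For each $t>0$ we then eventually have $\mathcal Z^{t/2}\subset(Z_n/R_n)^t\subset\mathcal Z^{2t}$. By Fatou's lemma, on the event $\{1/A<d(\mathcal Z)<A\}$ the inequalities
$$|\mathcal Z^{4A/\lambda}|\ge A^2\lambda^{-1+\varepsilon},\qquad|\mathcal Z^{A/(2\lambda)}|\le A^2\lambda^{-\varepsilon}$$
hold except with probability $C_A/\lambda$.

Apply the Borel–Cantelli lemma along $\lambda=2^j$, and then let $A\to\infty$. Almost surely there are random constants $c,C>0$ such that
$$c\,t^{1-\varepsilon}\le|\mathcal Z^t|\le C\,t^{\varepsilon}\qquad\text{for all small }t.$$
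The lower and upper box dimensions are the lower and upper limits of $2-\log|\mathcal Z^t|/\log t$ as $t\to0$. Both therefore lie in $[1+\varepsilon,2-\varepsilon]$. ∎

## References

1. E. Arikök, C. Panagiotis, N. Pischke, T. Powell, *Quantitative sub-ballisticity of self-avoiding walk on $\mathbb Z^d$*, arXiv:2610.40520.
2. C. Bishop, P. Jones, R. Pemantle, Y. Peres, *The dimension of the Brownian frontier is greater than 1*, J. Funct. Anal. 143 (1997).
3. D. Brydges, J. Imbrie, *Branched polymers and dimensional reduction*, Ann. of Math. 158 (2003).
4. D. Brydges, J. Imbrie, *Dimensional reduction formulas for branched polymer correlation functions*, J. Stat. Phys. 110 (2003).
5. E. Derbez, G. Slade, *The scaling limit of lattice trees in high dimensions*, Comm. Math. Phys. 193 (1998).
6. H. Duminil-Copin, A. Hammond, *Self-avoiding walk is sub-ballistic*, Comm. Math. Phys. 324 (2013).
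7. T. Hara, G. Slade, *The number and size of branched polymers in high dimensions*, J. Stat. Phys. 67 (1992).
8. P. Jones, *Rectifiable sets and the traveling salesman problem*, Invent. Math. 102 (1990).
9. H.-P. Hsu, W. Nadler, P. Grassberger, *Simulations of lattice animals and trees*, J. Phys. A 38 (2005).
10. I. Jensen, *Enumerations of lattice animals and trees*, J. Stat. Phys. 102 (2001).
11. R. Kenyon, P. Winkler, *Branched polymers*, Amer. Math. Monthly 116 (2009); problem numbers refer to arXiv:0709.2325.
12. N. Madras, *A rigorous bound on the critical exponent for the number of lattice trees, animals, and polygons*, J. Stat. Phys. 78 (1995).
13. N. Madras, *A pattern theorem for lattice clusters*, Ann. Comb. 3 (1999).
14. OpenAI, *Mass and covering exponents for fixed-length honeycomb walks*, preprint, github.com/openai/math (2026).
15. G. Parisi, N. Sourlas, *Critical behavior of branched polymers and the Lee–Yang edge singularity*, Phys. Rev. Lett. 46 (1981).
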